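# On the existence of Gaussian diffusions: Quasisymmetric uniformization for annularly linearly connected spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact, doubling, annularly linearly connected metric space is quasisymmetric to a geodesic space with a doubling measure and a $(1,p)$-Poincaré inequality, where $p>1$ is arbitrary. In particular, its conformal gauge contains a metric for which some symmetric diffusion satisfies the parabolic Harnack inequality with walk dimension two. No self-similarity, symmetry or restriction on the topological dimension is assumed. The theorem applies to every connected boundary of a hyperbolic group without local cut points, and to metric two-spheres that are not quasispheres. The spaces obtained have a one-dimensional differentiable structure, and their measure is the energy measure of a single function.

## 1 Introduction

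*Which spaces carry a diffusion with Gaussian heat kernel, if the metric may be changed quasisymmetrically?* We show that a mild connectivity condition is enough.

The question grows out of the work of Kajino and Murugan [KM]. They start from a symmetric diffusion on a doubling metric space that satisfies the elliptic Harnack inequality. After a time change and a quasisymmetric change of metric, they obtain the parabolic Harnack inequality $\mathrm{PHI}(\beta)$ for any $\beta>2$ [KM, Theorem 2.10]. The value $\beta=2$, which corresponds to two-sided Gaussian heat kernel estimates, is much harder to reach. It is attained on the two-dimensional Sierpiński gasket [Kig], but not on the Vicsek set or on the gaskets of higher dimension [KM, Subsection 6.3]. Such a failure may be caused by the particular diffusion. It may also be caused by the conformal gauge itself, in which case no diffusion will do.

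The same question arises in analysis on metric spaces. A complete metric space with a doubling measure and a Poincaré inequality is called a *PI space*. PI spaces support quasiconformal analysis [HK] and a first order calculus [Che], and for the exponent two they carry Gaussian diffusions. Much work has gone into finding them in a given conformal gauge, especially on boundaries of hyperbolic groups [Kle, BoK]. That work asks for Ahlfors regularity as well, which ties the problem to the attainment of the Ahlfors regular conformal dimension. Attainment is now known to fail for self-similar spaces with the combinatorial Loewner property [AE1] and for products of Sierpiński carpets [AE2].

Our main result (Theorem 2.3) says that these obstructions disappear when Ahlfors regularity is relaxed to volume doubling:

> *Every compact, doubling, annularly linearly connected metric space is quasisymmetric to a PI space, and carries a Gaussian diffusion in the new metric.*

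The hypotheses are quasisymmetrically invariant and usually easy to check. They hold for the Sierpiński carpet, the Menger sponge, snowflaked manifolds of dimension at least two, and many boundaries of groups.

We briefly review earlier constructions. Semmes [Sem] proved Poincaré inequalities on Ahlfors $n$-regular, linearly locally contractible $n$-manifolds, and Bourdon and Pajot [BP] on boundaries of certain hyperbolic buildings. Further examples are Laakso spaces [Laa], inverse limits of graphs [CK], and planar carpets [MTW, CE]. Kleiner and Schioppa [KS] built PI spaces of analytic dimension one and arbitrary topological dimension. In these works the space either has special structure or is built together with its Poincaré inequality. Here the gauge is prescribed.

Several ideas in the proof come from elsewhere. Refining a graph together with a height function and a flow is modelled on [CK] and [KS]. Constructing doubling measures and metrics one scale at a time goes back to [VK] and [Car]. Our graph approximations rest on a lemma of Mackay [Mac1], and are fat minors in the sense of [GP]. We also use ear decompositions and the steepest path algorithm of [LLPSU].

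**Notation 1.1.**

(a) $B(x,r)$ is the open ball for the given metric $d$, and $\operatorname{osc}(u,E)=\sup_Eu-\inf_Eu$. A continuum is a non-empty compact connected set.

(b) A constant is *structural* if it depends only on the constants in Definition 2.1. In Sections 3 and 4, $C$ and $c$ are positive structural constants whose values may change, and $C(b)$ may also depend on $b$.

(c) A positive function on the edges, or on the vertices, of a graph is *$K$-gentle* if its values at adjacent edges, or adjacent vertices, have ratio at most $K$.

## 2 Framework and results

### 2.1 Connectivity and Poincaré inequalities

Throughout, $(X,d)$ is a compact metric space with at least two points.

**Definition 2.1.** $X$ is *doubling* if, for some $N$, every ball is covered by $N$ balls of half the radius. It is *annularly linearly connected* if there is $A\ge2$ such that:

- **(A1)** any two points $x,y$ are joined by a curve of diameter at most $A\,d(x,y)$;
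- **(A2)** any two points of $B(z,2r)\setminus B(z,r)$ are joined by a curve in $B(z,Ar)\setminus B(z,r/A)$.

**Definition 2.2.** The *conformal gauge* $\mathcal J(X,d)$ is the set of metrics $\theta$ on $X$ for which there is a homeomorphism $\eta$ of $[0,\infty)$ with $\theta(x,y)/\theta(x,z)\le\eta(d(x,y)/d(x,z))$ whenever $x\ne z$. Put $\operatorname{Lip}u(x)=\limsup_{y\to x}|u(y)-u(x)|/\theta(x,y)$. We say that $(X,\theta,\mu)$ supports a *$(1,p)$-Poincaré inequality* if, for some $C\geq 1$,
$$\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\le Cr\Big(\frac1{\mu(CB)}\int_{CB}(\operatorname{Lip}u)^p\,d\mu\Big)^{1/p}$$
for all Lipschitz functions $u$ and all $\theta$-balls $B$ of radius $r$. Here $u_B$ is the mean of $u$ on $B$.

For a doubling measure on a complete space, this is equivalent to the usual formulation with upper gradients. It also implies that $\theta$ is bi-Lipschitz equivalent to its length metric [HKST, Theorems 8.4.2 and 8.3.2].

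### 2.2 Main results

**Theorem 2.3 (Universality of Poincaré inequalities).** *Let $(X,d)$ be compact, doubling and annularly linearly connected, and let $p>1$. Then there are a geodesic metric $\theta\in\mathcal J(X,d)$, a doubling measure $\mu$ on $(X,\theta)$ and a $\theta$-Lipschitz function $h$ with the following properties.*

*(a) $(X,\theta,\mu)$ supports a $(1,p)$-Poincaré inequality.*

*(b) The oscillation of $h$ on a $\theta$-ball of radius $r\le\operatorname{diam}(X,\theta)$ is comparable to $r$. For every Lipschitz function $u$ and $\mu$-a.e. $x$, there is a unique number $\partial u(x)$ with*
$$u(y)-u(x)=\partial u(x)\,(h(y)-h(x))+o(\theta(x,y))\qquad\text{as }y\to x.$$

We refer to [KM, Section 2] for Dirichlet forms, energy measures $\Gamma$ and $\mathrm{PHI}(2)$.

**Corollary 2.4.** *Take $p=2$ in Theorem 2.3. The form $\mathcal E(u,u)=\int(\partial u)^2d\mu$ on Lipschitz functions is closable in $L^2(X,\mu)$. Its closure is a strongly local regular Dirichlet form satisfying $\mathrm{PHI}(2)$ with respect to $\theta$, and $\mu=\Gamma(h,h)$.*

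*Proof.* By (b), $|\partial u|$ is comparable to $\operatorname{Lip}u$ a.e. In a PI space $\operatorname{Lip}u$ is the minimal weak upper gradient of $u$, and Lipschitz functions are dense in the Sobolev space $N^{1,2}$ [Che, HKST]. So the form is closable, with domain $N^{1,2}$. The chain rule for $\partial$ shows that the closure is Markovian and strongly local, with $d\Gamma(u,u)=(\partial u)^2d\mu$. Lipschitz cutoff functions give the cutoff Sobolev inequality with exponent two. Together with volume doubling and the Poincaré inequality, this implies $\mathrm{PHI}(2)$ by [KM, Theorem 4.5]. ∎

**Corollary 2.5.** *If the boundary of an infinite hyperbolic group is connected and has no local cut points, then it is quasisymmetric to a PI space.*

Indeed, such a boundary is doubling and annularly linearly connected [Mac2].

**Corollary 2.6.** *There is a geodesic metric two-sphere with a doubling measure and a $(1,2)$-Poincaré inequality that is not quasisymmetric to the round sphere.*

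*Proof.* Apply Theorem 2.3 to the double of the square $[0,1]^2$ with the metric $|x-x'|+|y-y'|^{1/2}$. This space has conformal dimension $3$ (see [MT]). ∎

By contrast, an Ahlfors regular Loewner two-sphere is always a quasisphere [BK].

**Remark 2.7.** The doubling property and (A1) are necessary for (a). Condition (A2) cannot simply be omitted. In the Vicsek set every nonconstant curve contains a segment from a fixed countable family of line segments. These are porous, so their union $Y$ is null for every doubling measure. For any metric in the gauge, $\infty\cdot\mathbf 1_Y$ is then an upper gradient of every function, and no Poincaré inequality holds.

### 2.3 Outline of the proof of Theorem 2.3

We approximate $X$ at each scale by a graph of degree at most three which embeds, with room to spare, in the graphs at much finer scales (Section 3). On each graph we construct a height function $h$ and a flow $J$ running uphill along every edge. An edge $e$ is given length $dh(e)$ and mass $J(e)\,dh(e)$. Under refinement the flow and the height differences are conserved exactly.

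The main difficulty is to keep $dh$ and $J$ comparable on adjacent edges through infinitely many scales, while preventing the level sets of $h$ from becoming shortcuts. Each refinement has three steps (Section 4).

1. We make $h$ nearly constant on small plateaus of distinct heights. A level set must then run inside the thin walls between plateaus, which makes it long.
2. We grade the heights near these walls, which restores the comparability of $dh$.
3. We surround heavy flow lines by layers of lighter ones, which restores the comparability of $J$.

In Section 5 we pass to the limit. The repeated refinements of one edge form a flow between its endpoints. Its density is bounded in $L^{p/(p-1)}$, and this gives the Poincaré inequality.

## 3 Graph approximations

From now on $X$ is doubling and annularly linearly connected.

### 3.1 Models of graphs

**Definition 3.1.** The *cells* of a graph are its vertices and edges. An *$s$-model* of a finite graph is a family of continua $Z_c\subset X$, called *pieces*, indexed by the cells. We require that $Z_v$ meets $Z_e$ when $v$ is an endpoint of $e$, and that any other two distinct pieces are at distance at least $s$.

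**Proposition 3.2.** *There are structural constants $C_0,L$ and a number $r_0>0$ with the following property. For each $r\le r_0$ there is a finite connected simple graph $G_r$, whose vertices are points of $X$ and have degree two or three, such that:*

- **(G1)** *$G_r$ has an $r$-model with $v\in Z_v$ and with pieces of diameter at most $C_0r$.*
- **(G2)** *Every point of $X$ is within $C_0r$ of a vertex. Any two vertices within $C_0r$ of a continuum $E$ are joined by a path within $C_0^2r$ of $E$.*
- **(G3)** *Any two adjacent edges lie on a cycle of length at most $L$.*

We need two lemmas.

**Lemma 3.3.** *Suppose that a graph of degree at most three has an $s$-model, and let $t\le s/C$. Then a subdivision of it has a $t/C$-model with pieces of diameter at most $Ct$. Each new piece lies within $Ct$ of an old piece, from which we say it descends. The descendants of a connected subgraph are connected.*

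*Proof.* Let $\mathcal N$ be a maximal $t$-separated set. By [Mac1, Lemma 3.1] there are continua $V_x$, $x\in\mathcal N$, of diameter at most $Ct$ with two properties: $V_x$ contains all points of $\mathcal N$ within $2t$ of $x$, and any two of these sets either meet or are at distance at least $t/C$. Let $I$ be their intersection graph. Let $I_c$ be the subgraph induced by the points $x$ with $d(x,Z_c)<t$. Each $I_c$ is connected. Those of incident cells meet, and the others are far apart.

For an edge $e=uv$, take a shortest path in $I_e$ from a vertex adjacent to $I_u$ to a vertex adjacent to $I_v$. Let $v$ have degree three, and let $z_1,z_2,z_3$ be the ends of these paths next to $I_v$. In the graph induced by $I_v\cup\{z_1,z_2,z_3\}$, take a shortest path $P$ from $z_1$ to $z_2$, and a shortest path from $z_3$ to $P$. If the latter is nontrivial, only its last vertex outside $P$ has neighbours on $P$, and they lie among three consecutive vertices. Contract this vertex together with the segment of $P$ spanned by its neighbours. Vertices of smaller degree need only $P$, or a single vertex of $I_v$.

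The union of all these paths is an induced subgraph of $I$, and after the contractions it is a subdivision of the given graph. Take its sets $V_x$ alternately as vertex and edge pieces, merging two consecutive ones where parity requires it. ∎

**Lemma 3.4.** *Suppose that a graph of degree at most three has an $s$-model, and let $\Gamma_0$ be a subgraph. Let $\gamma$ be a curve that joins pieces in different components of $\Gamma_0$ and stays at distance at least $s$ from the pieces not in $\Gamma_0$. Then we can subdivide the graph and add an edge between the descendants of two different components of $\Gamma_0$, so that the degrees remain at most three and the new graph has a $cs$-model. Every new piece lies within $s/2$ of $\gamma$ or of a piece from which it descends. Curves at mutual distance at least $10s$ can be treated simultaneously.*

*Proof.* Apply Lemma 3.3 with $t$ a small structural multiple of $s$. The pieces of vertices of degree three now have diameter at most $Ct$ and are $s/2$ apart. Prolong $\gamma$ slightly along the new model, so that its ends lie on new pieces at distance at least $200ACt$ from those of degree three. By (A2) we can divert $\gamma$ to stay at distance at least $50Ct$ from all pieces of degree three, moving it by less than $s/4$.

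Let $t'=t/(10AC)$. Some subcurve of $\gamma$ has its ends at distance $t'$ from two different components, and stays at distance at least $t'$ from all pieces. Make it the piece of the new edge. Join each of its ends to a nearest piece by a curve of diameter at most $At'$. If that piece is a vertex piece, add the curve to it. Otherwise merge the curve, the edge piece and its two vertex pieces into one vertex piece. The vertices involved had degree at most two, and the result is a $t'$-model. ∎

*Proof of Proposition 3.2.* Let $\mathcal N$ be a maximal $\ell$-separated set, with $\ell$ small. For $x,y\in\mathcal N$ with $d(x,y)\le2\ell$, fix a curve $\gamma_{xy}$ of diameter at most $2A\ell$ joining them. Split these pairs into $C$ classes so that the curves in one class are $100A\ell$ apart. Start from the graph on $\mathcal N$ with no edges, viewed as an $\ell/(100A)$-model, and treat the classes in turn.

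Suppose that the current graph has an $s$-model. For a pair in the current class, let $\Gamma_{xy}$ be spanned by the cells whose pieces come within $\ell$ of $\gamma_{xy}$. It has at most $C(\ell/s)^C$ components. While the vertices representing $x$ and $y$ lie in different components, apply Lemma 3.4 to $\gamma_{xy}$, prolonged to reach their pieces. Then replace $\Gamma_{xy}$ by its descendants and the new edge. Do this for all pairs of the class at once.

Pieces move by less than $\ell/(50A)$ in total, so the lemma remains applicable. Each application lowers the number of components. The total number of applications is therefore bounded by a structural constant.

After a last application of Lemma 3.3 we have a simple graph $\Gamma$ with an $r$-model, where $r=c\ell$. Place each vertex in its piece. Every vertex is joined to a vertex representing a point of $\mathcal N$ by a path of diameter at most $Cr$, and so are the two vertices of each pair. Hence any two vertices on a continuum $E$ are joined by a path within $Cr$ of $E$.

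By (A2), there is then a structural multiple $t$ of $r$ with the following property. For each vertex $x$, any two vertices in $B(x,2t)\setminus B(x,t)$ are joined by a path in $B(x,Ct)$ that avoids $x$. So exactly one component of $\Gamma-x$ is not contained in $B(x,t)$. In the tree of blocks and cut vertices of $\Gamma$, orient the edges towards these large components. A sink of this tree is a block, which we take as $G_r$.

Every vertex of $\Gamma$ is within $t$ of $G_r$, and simple paths between vertices of $G_r$ stay in $G_r$. This gives (G1) and (G2). Since $G_r-x$ is connected, each neighbour of $x$ in $G_r$ is joined in $G_r-x$, inside $B(x,2t)$, to the annulus above. This gives (G3). ∎

An *ear* of a subgraph $F$ is a path with distinct ends in $F$ that has no other vertex and no edge in $F$. If $F$ has no isolated vertices, then (G3) implies:

$$\text{each edge outside }F\text{ with an endpoint in }F\text{ begins an ear of length at most }L.\tag{3.1}$$

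### 3.2 Embedding in a finer approximation

Let $G=G_r$ and $G'=G_{r/b}$, with $b$ large. Let $d'$ be the graph metric of $G'$, and $N_t(\cdot)$ the corresponding closed neighbourhoods. Put $R=\lfloor cb\rfloor$.

**Lemma 3.5.** *There are connected subgraphs $U_c$ of $G'$, indexed by the cells of $G$, vertices $Sv\in U_v$, and paths $P_e$ from $Su$ to $Sv$ for the edges $e=uv$, such that:*

- **(M1)** *$U_c$ lies within $Cr$ of $c$. Two distinct sets $U_c$ meet if their cells are incident, and are at $d'$-distance at least $100R$ otherwise.*
- **(M2)** *The paths $P_e$ form a subdivision $M$ of $G$. The path $P_e$ consists of a "leg" in $U_u$, a shortest path from $U_u$ to a vertex at distance $10R$ from it, a "middle part" in $U_e$ at distance at least $10R$ from $U_u\cup U_v$, a shortest path of length $10R$ to $U_v$, and a leg in $U_v$.*
- **(M3)** *The distance between $e$ and $\tilde e$ in $G$ is at most $C(1+d'(P_e,P_{\tilde e})/R)$. Every vertex of $G'$ is within $d'$-distance $C(b)$ of $M$.*

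*Proof.* Let $U_c$ be the union of paths, given by (G2), between the vertices of $G'$ within $C_0r/b$ of $Z_c$. This gives (M1).

In $U_e$ take a path from $N_{10R}(U_u)$ to $N_{10R}(U_v)$ that meets these sets only at its ends, and prolong it by shortest paths to $U_u$ and $U_v$. The resulting paths are disjoint. Join their two or three ends in $U_v$ by a minimal tree. Let $Sv$ be the median of the ends, or any vertex of the tree if there are only two. This gives (M2).

For (M3), cut a shortest path in $G'$ into segments of length at most $R$. Each has diameter at most $r$, so (A1) and (G2) apply to it in $G$. The last assertion also follows from (A1) and (G2). ∎

We call $U_v$ a *hub* and $P_e$ a *line*. We fix one edge in the middle part of $P_e$, its *wall edge*. The vertices of $P_e$ on the two sides of the wall edge receive the *labels* $u$ and $v$ respectively.

## 4 Refinement of flows

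### 4.1 Flow structures

**Definition 4.1.** A *flow structure* on $G=G_r$ is a pair $(h,J)$. Here $h$ is a function on the vertices that differs at the two ends of each edge. We orient each edge $e=(e^-,e^+)$ so that $dh(e)=h(e^+)-h(e^-)>0$. The function $J$ is a unit flow between two vertices with $J(e)>0$ for every $e$. We put $m(e)=J(e)\,dh(e)$.

A *refinement* of $(h,J)$ is a flow structure $(h',J')$ on a finer graph, together with a map $S$ on vertices such that $h'\circ S=h$, and signed unit flows $T_e$ from $Se^-$ to $Se^+$ such that $J'=\sum_eJ(e)T_e$. It has *constant* $N$ if
$$\sum_f|T_e(f)|\,dh'(f)\le N\,dh(e),\qquad\sum_eJ(e)|T_e(f)|\le NJ'(f).\tag{4.1}$$
It has *range* $t$ if $Sv$ is within $t$ of $v$ and $T_e$ is supported within $t$ of $e$.

Refinements can be composed; constants multiply and ranges add. The signed kernel $\nu(e,f)=J(e)T_e(f)\,dh'(f)$ has marginals $m$ and $m'$. By (4.1), the marginals of $|\nu|$ are at most $Nm$ and $Nm'$. For a function $\psi$ on the edges of $G$, define $\psi'$ by
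$$\psi'J'=\sum_e\psi(e)J(e)T_e .$$
Thus $\psi'(f)$ is a linear combination of nearby values of $\psi$. The coefficients sum to $1$, and their absolute values sum to at most $N$.

The following definitions involve a structural constant $C_1$, a large parameter $a$, and $K=a^\delta$ with $\delta>0$ small. Put $C_2=100C_1$ and $\kappa=L+10$. For a vertex $v$, let $\rho(v)$ be the oscillation of $h$ on the vertices in $B(v,C_2r)$. Let $g(v)$ be the minimum of $|h(v)-h(v')|$ over the other vertices $v'$ in this ball. Let $\omega\psi(e)$ be the oscillation of $\psi$ on the edges within $4C_1r$ of $e$.

We call $(h,J)$ *regular* if:

- **(R1)** $J$ is $a^\kappa$-gentle.
- **(R2)** For every $v$, the heights of any two distinct vertices in $B(v,C_2r)$ differ by at least $\rho(v)/K$.

Then $\rho/K\le dh\le\rho$ and $g\ge\rho/K$, and $\rho$ varies by a factor of at most $K^C$ on balls of radius $Cr$.

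**Proposition 4.2.** *There are structural constants $C_1,\delta_0$ with the following property. Let $0<\delta\le\delta_0$ and $\varepsilon>0$. For all large $a$ there is $b\ge a$ such that every regular flow structure on $G_r$, $r\le r_0$, has a regular refinement on $G_{r/b}$ with constant $27$ and range $C_1r$, satisfying:*

*(a) $\rho'(x)\le\frac12\max\{\rho(v):d(v,x)\le C_1r\}$ for every new vertex $x$.*

*(b) For every new vertex $x$ there is an old vertex $v$ with $d(v,x)\le C_1r$ and*
$$|h'(x)-h(v)|\le g(v)/10+K^C\rho'(x).$$

*(c) For every $\psi$ and every $q\ge1$,*
$$\sum_fm'(f)\,\omega\psi'(f)^q\le\varepsilon\,C^q\sum_em(e)\,\omega\psi(e)^q .$$

The proof occupies the rest of this section. It passes through the graphs
$$G^0=G_r,\quad G^1=G_{r/a},\quad G^2=G_{r/(ab_2)},\quad G^3=G_{r/(ab_2b_3)}.$$
At each step $M$, $P_e$, $R$ and $d'$ refer to Lemma 3.5 for the two graphs concerned.

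The parameters are chosen in the following order.

1. The constant $C_1$ is determined by the radii that appear in the first two steps.
2. The third step determines structural constants $b_3$ and $L_1$, and the second step then gives a structural constant $C_3$. We put $\lambda=K^{1/(6C_3)}$.
3. We take $\delta_0$ so small that every power $K^C$ below is at most $a^{1/10}$.
4. We choose $b_2$, depending on $\delta$.
5. Finally, $a$ is so large that $\log a$ and all constants independent of $a$ are at most $\lambda$.

By doubling there is a structural $D$ such that the balls of radius $Cr$ below contain at most $a^D$ edges of $G^1$ or $G^2$. For $x\in X$ put $\Delta(x)=2\rho(v)$, where $v$ is a vertex of $G^0$ nearest to $x$. For an edge, $\Delta$ is evaluated at either endpoint.

In the first two steps we construct only the heights. The next lemma supplies the flow.

**Lemma 4.3.** *Let $(h,J)$ be a flow structure on $G^0$ or $G^1$ with $dh\ge a^{-D-1}\Delta$. Let $h'$ be a function on the next graph that differs at the ends of each edge, with $h'\circ S=h$ and $|dh'|\le K^C\Delta$. Suppose that $h'$ is increasing along each line. Suppose also that each edge $f\notin M$ lies on an increasing ear of $M$ of diameter at most $Cr$. Then $h'$ is part of a refinement $(h',J')$ with constant $3$ and range $Cr$, and*
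$$a^{-3D-4}\min J\le J'(f)\le2\max J,$$
*where the extrema are over the edges within $Cr$ of $f$.*

*Proof.* Close the ear through $f$ by a path in $M$, using (A1) and (G2). This gives a cycle $Y_f$ of diameter at most $Cr$. Let $\epsilon_f=a^{-3D-4}\min J$, with the minimum over a ball of radius $Cr$ that contains all edges whose lines meet $Y_f$. Assign $f$ to one of these edges. Regarding paths and cycles as unit flows, put
$$T_e=P_e+J(e)^{-1}\sum_{f\text{ assigned to }e}\epsilon_fY_f .$$
Outside $M$ every contribution to $J'=\sum_eJ(e)T_e$ is positive. On $P_e$ the cycles contribute at most $J(e)/a$ in total. The variation of $h'$ along $P_e$ is $dh(e)$. The cycles add at most $a^{-3D-4}a^{2D}K^C\Delta\le dh(e)$ to the first sum in (4.1). All the assertions follow. ∎

### 4.2 The first step: plateaus

List the vertices of the coarser graph by increasing height, breaking ties arbitrarily. An *ordered labelling* of a subgraph $F$ of the finer graph assigns a coarse vertex $\pi(x)$ to each vertex $x$ of $F$. It also gives a linear order $\prec$ in which the label classes are intervals, arranged as in this list.

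To *add an ear* with ends $x\prec y$, we give its inner vertices the label of $x$ and insert them, in order, immediately after $x$. The ear is then increasing. Given an ordered labelling of the whole graph and numbers $\eta(v)>0$, we put
$$h'(x)=h(\pi x)+\eta(\pi x)\,n(x),\tag{4.2}$$
where $n(x)\in\mathbb Z$ is the position of $x$ in its class relative to $S\pi x$.

We apply this to $G^0$ and $G^1$. Start with $M$ and its labels, ordered so that every line is increasing. Split the vertices of $G^0$ into $C$ classes, each separated by a large structural multiple of $r$. Treat the classes in turn. For each $v$ in the class, add ears of length at most $L$ inside $B(v,Cr)$ until all edges within $2C_0r$ of $v$ are covered. This is possible by (3.1), since those edges are joined to $M$ inside $B(v,Cr)$.

Each ear ends on $M$, on earlier ears of the same ball, or on ears of earlier classes. As there are only $C$ classes, we obtain $d(x,\pi x)\le Cr$. For the same reason, prolonging an ear at both ends along older ears gives an increasing ear of $M$ of diameter at most $Cr$.

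Define $h_1$ by (4.2) with $\eta(v)=g(v)/(10a^D)$. Then $h_1$ orders adjacent vertices as $\prec$ does, and
$$|h_1(x)-h(\pi x)|\le\frac{g(\pi x)}{10},\qquad dh_1\ge a^{-D-1}\Delta,\qquad\operatorname{osc}(h_1,B(x,r))\le\Delta(x).\tag{4.3}$$
Lemma 4.3 provides $J_1$.

### 4.3 The second step: grading the heights

**Lemma 4.4.** *Let $L_1\geq L$ be given and let $b_2$ be large. Then $(h_1,J_1)$ has a refinement $(h_2,J_2)$ on $G^2$ with constant $3$ and range $Cr$, and there is a positive function $w$ on the vertices of $G^2$, such that:*

*(i) $|dh_2|\le20\Delta/R$.*

*(ii) On $N_{L_1}(x)$ the function $w$ varies by a factor of at most $\lambda^{C_3}$. The heights of distinct vertices there differ by an amount in $[\lambda^{-C_3}w(x),\lambda^{C_3}w(x)]$.*

*(iii) For each $x$ there is a vertex $v$ of $G^0$ within $Cr$ such that $|h_2(x)-h(v)|\le g(v)/10+K^Cw(x)$.*

*(iv) $J_2$ is $a^{\kappa'}$-gentle.*

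*Here $C_3$ does not depend on $b_2$ or $\delta$. The exponent $\kappa'$ and the radii $Cr$ are structural and do not depend on $L_1$.*

*Proof.* Take $b_2$ so large that $R\geq 2L_1$ and $\lambda^{R-1}\ge a^{D+3}$. Distances between edges are measured in the line graph.

**Step 1: a reference function and a gauge.** Put $H_0=h_1(v)$ on $N_{5R}(U_v)$, and $H_0=h_1(e^-)$ on the rest of $N_{40R}(U_e)$. Elsewhere let $H_0$ be the height of a nearest vertex of $G^1$. With $\beta(s)=\min\{1,(1-s/R)^+\}$, define
$$H(x)=\min H_0+\int_{\min H_0}^\infty\beta\big(d'(x,\{H_0>t\})\big)\,dt .$$
On each edge, $|dH|$ is at most $1/R$ times the oscillation of $H_0$ within distance $R+1$. Moreover $H=h_1(v)$ on $N_{4R}(U_v)$, and
$$H(x)=h_1(e^-)+dh_1(e)\,\beta\big(d'(x,U_{e^+})-5R\big)\quad\text{on }N_{12R}(U_e).$$
So $H$ is constant along $P_e$, except on $R$ consecutive edges of the upper shortest path. On each of these it rises by $dh_1(e)/R$.

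Let $\alpha(v)=\min_{e\ni v}dh_1(e)$. Define $W_0=4\alpha(v)/R$ on the legs in $U_v$, $W_0=4\,dh_1(e)/R$ on the rest of $P_e$, and $W_0=4\Delta/R$ outside $M$. Put
$$W(f)=\min\{\lambda^{d'(f,f')}W_0(f'):d'(f,f')\le R\}.$$
By (4.3) and the choice of $R$, the minimum is attained with $d'(f,f')<R$. Hence $W$ is $\lambda$-gentle. Considering the three kinds of minimizing edge $f'$ in turn, we get
$$|dH|\le W/4,\qquad a^{-D-2}\Delta\le W\le4\Delta/R.\tag{4.4}$$
Along $P_e$, the function $W$ is first non-decreasing, then equal to $4\,dh_1(e)/R$ on a stretch containing the edges where $H$ rises, and then non-increasing. For a vertex $x$, let $W(x)$ be the minimum of $W$ over the edges at $x$.

**Step 2: heights on $M$.** On $P_e$ fix an edge $f_*$ where $H$ rises. Before $f_*$, let $h_2-H$ be the sum of $\lambda^{-3}W$ over the preceding edges of $P_e$. After $f_*$, let it be minus the sum over the following edges. A line has at most $\lambda$ edges, so $|h_2-H|\le W/\lambda$ at each vertex. Also $h_2\circ S=h_1$, and $h_2$ rises by at least $\lambda^{-3}W$ on each edge of $P_e$.

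To *separate* some vertices with tolerances $t(x)$ means the following. We move their heights one after another, by at most $t(x)$. The new height of $x$ must differ by at least $c\,t(x)$ from the heights of all previously treated vertices in $N_{2L_1}(x)$. This is possible, with $c$ depending only on $L_1$, because degrees are at most three.

Separate the vertices of $M$ with tolerances $\lambda^{-5}W(x)$, treating the vertices $Sv$ first and not moving them. The lines remain increasing. By (4.4), the heights at the ends of any path between vertices of $M$ differ by at most its $W$-length.

**Step 3: extension.** Let $\tau_j=2^{-j}\max W$ and $\ell_j=\min(W,\tau_j)$. The vertices of $M$ are *fixed in round* $0$. A *free path* has distinct fixed ends and at least one inner vertex, and none of its inner vertices is fixed. Its *slope* in round $j$ is the height difference of its ends divided by its $\ell_j$-length.

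In round $j\ge1$, as long as some free path has slope greater than $1$, take one of maximal slope. Fix its inner vertices by interpolating linearly with respect to $\ell_j$. At the end of the round, separate the newly fixed vertices with tolerances $\frac1{10}\min(W(x),\tau_j)$.

Fixing a steepest path does not increase the maximal slope. Indeed, let the path rise from $x$ to $y$ with slope $\sigma$. Let $Q$ be an edge or a free path from one of its inner vertices $z$ to a higher fixed vertex $z'$. Follow the path from $x$ to $z$ and then $Q$, continuing to $y$ if $z'$ lies on the path. This was a free path before, so $h_2(z')-h_2(z)\le\sigma\,\ell_j(Q)$. Lower vertices $z'$ are treated in the same way.

Consequently all slopes are at most $2$ at the end of a round, and at most $4$ at the start of the next. Write $\tau(x)=\tau_j$ if $x$ is fixed in round $j$. For every edge $f=xy$ with fixed ends,
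$$|dh_2(f)|\le5\min\{W(f),\tau(x),\tau(y)\}.\tag{4.5}$$
Along a path fixed in round $j\geq1$, the height rises by at least $\ell_j/2$ on each edge.

We claim that every vertex is eventually fixed, and that adjacent vertices $x,y$ satisfy
$$\tau(y)\ge c\min\{\tau(x),\lambda^{-C}W(x)\}.\tag{4.6}$$
Suppose that $x$ is fixed and $y$ is not at the end of round $j$. By (G3) there is a free path of length at most $L$ beginning with $xy$. By separation, the heights of its ends differ by at least $c\min\{\tau_j,\lambda^{-C}W(x)\}$. Once $L\tau_i$ is smaller than this, one of its inner vertices is fixed by the end of round $i$. If $y$ is still not fixed, we repeat the argument with a shorter free path beginning with $xy$. At most $L$ repetitions are needed, which proves the claim.

Put $w=\min(W,\tau)$. By (4.6), $w$ is $\lambda^C$-gentle. Now (i) and (ii) follow from (4.4), (4.5) and separation.

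**Step 4: distance to the old heights.** Each vertex $x$ is joined to an edge $f'$ of $M$ by a path of at most $C(b_2)$ edges such that its $W$-length and $W_0(f')$ are both at most $K^CW(x)$. To see this, suppose first that the minimum defining $W(x)$ is attained at an edge $f'$ of $M$. Then $W\le\lambda W(x)$ along a shortest path to $f'$. Otherwise $W(x)\ge K^{-C}\Delta(x)$, and any shortest path to $M$ will do.

On $f'$, the function $h_2$ differs from a nearby value of $h_1$ by at most $R\,W_0(f')$. With (4.4) and (4.5) we obtain, for some nearby vertex $v$ of $G^1$,
$$|h_2(x)-H(x)|\le K^CW(x),\qquad|h_2(x)-h_1(v)|\le K^CW(x).\tag{4.7}$$

We now replace $W$ by $w$ in the second estimate. Let $x=x_0,x_1,\dots$ be a shortest path to $M$. Let $i$ be the first index with $\tau(x_i)\ge\lambda^{-C}W(x_i)$, where $C$ is as in (4.6). It exists and is at most $C(b_2)$. If $i=0$, then $W(x)\le\lambda^Cw(x)$. Otherwise $w(x)=\tau(x)$, and (4.6) gives $\tau(x_k)\le C(b_2)w(x)$ for $k<i$, as well as $W(x_i)\le\lambda^{C}w(x)$ with a larger $C$. Apply (4.5) along the path, (4.7) at $x_i$, and then (4.3). This proves (iii).

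**Step 5: monotone paths to $M$.** Let $x\notin M$. Descend from $x$ along the path with which it was fixed. If the lower end is not in $M$, continue down the path with which that end was fixed, and so on. Along this walk $\tau$ is non-decreasing. We show that the walk stays within $Cr$ of $x$.

Let $\tau_*=K^{-C'}\Delta(x)$, with $C'$ a sufficiently large structural constant. While $\tau<\tau_*$, property (iii) places each height within $g(v)/5$ of some $h(v)$ with $v$ within $Cr$. Each step changes the height by at most $g(v)/10$. By the definition of $g$, the vertex $v$ cannot change. So this part of the walk has diameter at most $Cr$.

Consider the next $a^{1/2}$ steps, if there are so many. They stay in a ball of radius $r$, where $h_2$ has oscillation at most $K^C\Delta(x)$. A step along an edge with $W\ge\tau_*$ lowers $h_2$ by at least $\tau_*/2$, so there are at most $K^C$ such steps.

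Any other step lowers $h_2$ by at least $W/2$, and hence lowers $u=h_2-H$ by at least $W/4$. By (4.4) and (4.7),
$$W\ge K^{-C}\max\{|u|,a^{-D-2}\Delta(x)\},\qquad|u|\le K^C\Delta(x).$$
So a run of consecutive steps of this kind has length at most $K^C\log a$. The total is less than $a^{1/2}$, and therefore the walk reaches $M$ within these steps.

Ascending walks behave in the same way. Thus every edge outside $M$ lies on an increasing ear of $M$ of diameter at most $Cr$, and Lemma 4.3 provides $J_2$. Its bounds, applied twice, and (R1) give (iv). ∎

### 4.4 The third step: grading the flow

We now work with $G^2$ and $G^3$. For an edge $e$ of $G^2$, define the integer $j(e)$ by
$$a^{1-j(e)}<J_2(e)\le a^{2-j(e)}.$$
The values of $j$ on adjacent edges differ by at most $\kappa'+1$. Let $R_0$ be a structural constant such that edges of $G^3$ within $4C_1r/(ab_2b_3)$ of each other are at $d'$-distance at most $R_0$. We fix $b_3$ so that $R$ is a sufficiently large structural multiple of $R_0+\kappa'$.

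**The construction.** We build a subgraph $F$ of $G^3$ with an ordered labelling. We start from the empty graph and proceed in rounds $j\in\mathbb Z$. Each round has two phases.

*Lines.* For each $e$ with $j(e)=j$, let $x$ be the last vertex of $P_e$ before the wall edge that lies in $F$. If there is none, let $x=Se^-$. Define $y$ after the wall edge in the same way. Add the segment of $P_e$ from $x$ to $y$, with its labels. Its vertices labelled $e^-$ are inserted immediately after $x$, and those labelled $e^+$ immediately before $y$. The new edges have *weight* $J_2(e)$.

*Ears.* Call an ear *forbidden* if it meets $N_{5R}(U_v)$ for an endpoint $v$ of an edge $e$ with $j(e)\in\{j+1,j+2\}$. Add a maximal family of distinct, non-forbidden ears of the current $F$ that have length at most $L$ and pairwise disjoint interiors. Their edges have weight $a^{-j}$.

A given ear of length at most $L$ is forbidden in at most six rounds. In any other round it is added or it is shortened. By (3.1),
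$$\text{an edge with an endpoint in }F\text{ is added within }L+7\text{ rounds.}\tag{4.8}$$
In particular $F$ eventually becomes all of $G^3$.

**Origins.** From a vertex $x\in F$, descend along its ear to the lower end, and repeat until reaching a vertex that was added with a line $P_e$. We call this walk the *stem* of $x$, and $e_x=e$ its *origin*. The label is constant along the stem. During round $j$ the stem has length at most $Ln$, where $n=j-j(e_x)+1$.

For any edge $e$, (M3) gives $j(e)-j(e_x)\le C\kappa'(1+(d'(x,P_e)+Ln)/R)$. Since $R$ is large, it follows that
$$n\le2(j-j(e))+C\kappa'\big(1+d'(x,P_e)/R\big).\tag{4.9}$$
We draw three consequences.

*First, the insertion of lines is consistent with the labels.* Suppose that $x\in P_e\setminus\{Se^-,Se^+\}$ lies in $F$ just before $e$ is inserted. Then $x$ is an inner vertex of an ear, and by (4.9) its stem has length at most $R$. By (M1) and (M2), the edges $e_x$ and $e$ share a vertex $v$, and the stem lies in $N_{2R}(U_v)$. So $x$ has the label $v$, and it lies on the side of the wall edge belonging to $v$. Because of the forbidden ears, the stem and the line of $e_x$ were added by round $j(e)-3$.

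By induction, $Sv$ is therefore joined to $x$ by a walk in $F$ whose vertices all have label $v$ and whose edges all have weight at least $aJ_2(e)$. Prolonging the inserted segment by such walks gives a walk $P_e^*$ in $F$ from $Se^-$ to $Se^+$, of length at most $C(b_3)$.

*Second, the construction is local.* Let $x$ be an end of an ear added in round $j$. Choose $e$ with $d'(x,P_e)\le C(b_3)$. By (4.8), $j\le j(e)+C(b_3)$. So (4.9) bounds the length of the stem of $x$ by $C(b_3)$.

*Third, each ear can be closed up.* Let an ear with ends $x,y$ be added in round $j$. We claim that $x$ and $y$ are joined in the preceding $F$ by a walk of length at most $C(b_3)$.

If $e_x$ and $e_y$ are equal or adjacent, use the stems and the walks $P_{e_x}^*$ and $P_{e_y}^*$. Otherwise $d'(P_{e_x},P_{e_y})\ge80R$. If $t$ is the distance between these two edges in $G^2$, then (M3) gives $d'(P_{e_x},P_{e_y})\ge Rt/C$. The ear and the two stems cover this distance, so
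$$j-\min\{j(e_x),j(e_y)\}\ge Rt/C\ge(\kappa'+1)(t+1).$$
Hence all lines along a shortest path from $e_x$ to $e_y$ have been inserted, and we use their walks $P^*_e$. This proves the claim. All edges of the closing walk have weight at least $a^{1-j}$.

**The flow.** Let $Y$ be the closed walk formed by an ear of round $j$ and its closing walk. Assign the ear and $Y$ to the origin $e$ of the lower end, and note that $a^{-j}\le J_2(e)/a$. Assign the edges of an inserted segment of $P_e$ to $e$. Put
$$T_e=P_e^*+J_2(e)^{-1}\sum_{Y\text{ assigned to }e}a^{-j(Y)}\,Y,\qquad J_3=\sum_eJ_2(e)T_e,$$
where $j(Y)$ is the round of $Y$.

On each edge $f$, one contribution to $J_3(f)$ equals the weight of $f$ and points in the direction of $\prec$. All the others together are at most $C(b_3)/a$ times this weight. So $J_3$ is positive, and the second inequality of (4.1) holds with $N=3$. By (4.8), $J_3$ is $a^{L+10}$-gentle.

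Let $f$ be within $d'$-distance $R_0$ of the wall edge of $P_e$. By (4.8) it is added by round $j(e)+CR_0$. If it lies on an ear, then (4.9) shows that the stem of the lower end has length less than $R$. No other line is that close, so $f$ is assigned to $e$. Hence, for any function $\psi_2$ on the edges of $G^2$, with refinement $\psi_3$,
$$|\psi_3(f)-\psi_2(e)|\le\frac{C(b_3)}a\operatorname{osc}\psi_2,\tag{4.10}$$
where the oscillation is over the edges within graph distance $C(b_3)$ of $e$.

**The heights.** Label classes have at most $C(b_3)$ elements, and all labels near an edge or a walk above lie within graph distance $C(b_3)$ of each other. We fix $L_1$ larger than these distances, including those for balls of radius $C_2r/(ab_2b_3)$. Define $h_3$ from $h_2$ by (4.2) with $\eta(v)=\lambda^{-C_3-2}w(v)$.

By Lemma 4.4(ii), $h_3$ orders adjacent vertices as $\prec$ does. The heights of distinct vertices in $B(x,C_2r/(ab_2b_3))$ differ by an amount between $\lambda^{-2C_3-2}w(\pi x)$ and $2\lambda^{C_3}w(\pi x)$. By the choice of $\lambda$, this gives (R2) and $\rho_3(x)\ge w(\pi x)/K$.

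On the edges of $P_e^*$ other than the wall edge, $dh_3\le dh_2(e)/\lambda$. On the closed walks assigned to $e$, $dh_3\le K\,dh_2(e)$, while these walks carry flow at most $J_2(e)/a$. For large $a$, this gives the first inequality of (4.1) with $N=3$. It also gives
$$\sum\{m_3(f):f\text{ assigned to }e,\ f\text{ not its wall edge}\}\le\varepsilon\,m_2(e).\tag{4.11}$$

### 4.5 Completion of the proof of Proposition 4.2

Compose the three refinements, and let $b=ab_2b_3$. The result is regular and has constant $27$. The range of the third step is less than $r$, so we can fix $C_1$ larger than the total range and than all radii in Lemma 4.4, measured in units of $r$.

By Lemma 4.4(i), $\rho_3$ is at most $C(b_3)/R$ times the maximum of $\Delta$ nearby, where $R$ belongs to the second step. This gives (a) when $b_2$ is large. Part (b) follows from Lemma 4.4(iii) and the bound $w(\pi x)\le K\rho_3(x)$.

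For (c), let $e$ be an edge of $G^0$ within $(C_1+1)r$ of an edge $f$ of $G^3$. All values of $\psi_2$ and $\psi_3$ within $r$ of $f$ differ from $\psi(e)$ by at most $27\,\omega\psi(e)$. So $\omega\psi_3(f)\le C\,\omega\psi(e)$. If $f$ is a wall edge, (4.10) improves this to $\omega\psi_3(f)\le\varepsilon\,\omega\psi(e)$.

We may assume $\varepsilon\le1$. For wall edges, use $m_3(f)\le\sum_e|\nu(e,f)|$ and sum over $f$. For the other edges, first use (4.11), and then bound $m_2$ in the same way by the kernel of the first two steps. Both sums are at most $\varepsilon C^q\sum_em(e)\,\omega\psi(e)^q$. ∎

## 5 Metric and measure via flows

Fix $p>1$ and put $p'=p/(p-1)$. Choose $\delta$ so small that the powers $K^C$ in Subsection 5.1 are at most $a^{1/2}$. Choose $\varepsilon$ so that $\varepsilon C^q\le2^{-q}$ in Proposition 4.2(c) for $q=1$ and $q=p'$.

The graph $G_{r_0}$ is 2-connected, so it has an $st$-numbering [LEC]. This is an injective function $h_0$ for which every edge lies on an increasing path from a vertex $s$ to a vertex $t$. Let $J_0$ be the average of these paths. The pair $(h_0,J_0)$ is regular when $a$ is large.

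Fix such an $a$, and let $r_k=r_0b^{-k}$. Proposition 4.2 gives regular flow structures $(h_k,J_k)$ on $G_{r_k}$, each refining the previous one. Subscripts now refer to this sequence. Exponents of $K$ remain structural, but all other constants may depend on $a$, $b$ and $p$.

### 5.1 Construction of the metric

For $x\in X$, let $x_k$ be a nearest vertex of $G_{r_k}$, and write $\rho_k(x)=\rho_k(x_k)$. Iterating Proposition 4.2(a) gives
$$\rho_{k+n}(x)\le2^{-n}K^C\rho_k(x).\tag{5.1}$$
By Proposition 4.2(b), the limit $h(x)=\lim_kh_k(x_k)$ exists, and
$$|h(y)-h_k(x_k)|\le K^C\rho_k(x)\qquad\text{for }y\in B(x,2C_1r_k).\tag{5.2}$$
For a vertex $v$ of level $k$, put $\bar v=\lim_nS^nv$. This point is within $2C_1r_k$ of $v$, and $h(\bar v)=h_k(v)$. Hence
$$\operatorname{osc}(h,B(x,Cr_k))\ge\rho_k(x),\qquad\rho_{k+1}(x)\ge c\rho_k(x).\tag{5.3}$$

**Lemma 5.1 (No shortcuts).** *Let $E$ be a continuum that contains $x$ and is not contained in $B(x,10C_1r_k)$. If finitely many balls $B(y_i,r_{k_i})$ cover $E$, then $\sum_i\rho_{k_i}(y_i)\ge c\rho_k(x)$.*

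*Proof.* Passing to a subcontinuum, assume that $E$ lies in the closed ball of radius $10C_1r_k$ about $x$. Discard the balls that miss $E$. We use downward induction on $k$. If some $k_i\le k+1$, the claim follows from (5.1) and (5.3); this includes the start of the induction. So assume that $k_i\geq k+2$ for all $i$.

Consider the vertices $v$ of level $k$ in $B(x,12C_1r_k)$. They satisfy $g(v)\ge K^{-C}\rho_k(x)$. Suppose that $\operatorname{osc}(h,E)\ge g(v)/10$ for one of them. Since $E$ is connected, (5.2) gives $\operatorname{osc}(h,E)\le C\sum_i\rho_{k_i}(y_i)$, and the claim follows.

Otherwise let $s=h(x)$. By the definition of $g$, at most one of these vertices satisfies $|h_k(v)-s|<g(v)/2$. There is a subcontinuum $E'\subset E$ of diameter at least $r_k$ at distance more than $3C_1r_k$ from that vertex. For $y\in E'$, let $v$ be the vertex given by Proposition 4.2(b) for $y_{k+1}$. Using (5.2) at level $k+1$, we get
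$$\frac{g(v)}2\le|s-h_k(v)|\le\frac{g(v)}{10}+\frac{g(v)}{10}+K^C\rho_{k+1}(y).$$
Thus $\rho_{k+1}\ge K^{-C}\rho_k(x)$ on $E'$.

The set $E'$ contains at least $b/(10^3C_1)$ subcontinua that satisfy the hypothesis at level $k+1$ and are $10r_{k+1}$ apart. Each ball of the cover meets at most one of them. Apply the induction hypothesis to each and add. Since $b\geq a\ge10^3C_1K^C$, we obtain the claim with the same constant $c$. ∎

For $x\neq y$, let $k$ be the largest index with $d(x,y)\le r_k$, or $k=0$ if there is none. Put $\Theta(x,y)=\rho_k(x)+\rho_k(y)$. Let $\theta(x,y)$ be the infimum of $\sum_i\Theta(z_i,z_{i+1})$ over finite chains from $x$ to $y$.

Join consecutive points of a chain by curves as in (A1), and cover each curve by boundedly many balls of the corresponding level. Lemma 5.1 then shows that
$$c\,\Theta\le\theta\le\Theta .$$
So $\theta$ is a metric, and $\theta\in\mathcal J(X,d)$ by (5.1) and (5.3). By (5.2) and (5.3), $h$ is $\theta$-Lipschitz, and its oscillation on $\theta$-balls is comparable to their radius. For an edge $f$ of level $k$, the quantities $\theta(f^-,f^+)$, $dh_k(f)$ and $\rho_k(f^-)$ are comparable.

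### 5.2 Construction of the measure

Regard $m_k$ as a measure on $X$ with mass $m_k(f)$ at $f^-$. Its total mass does not depend on $k$. Let $\mu$ be a weak limit of a subsequence. The values of $m_k$ on adjacent edges are comparable. By the bounds on $\nu$, so are the values of $m_k$ and $m_{k+1}$ on nearby edges.

For an edge $e$ of level $k$, let $\psi^e_k=\mathbf 1_e$, and let $\psi^e_n$, $n\ge k$, be its successive refinements. Then $\psi_n^e$ is supported within $2C_1r_k$ of $e$, and $\sum_e\psi^e_n=1$. Moreover $\psi^e_nJ_n$ is a flow of strength $J_k(e)$ from $S^{n-k}e^-$ to $S^{n-k}e^+$. In particular $\int\psi_n^e\,dm_n=m_k(e)$.

**Lemma 5.2.** *For $q\in\{1,p'\}$ and $n\ge k$,*
$$\|\omega\psi^e_n\|_{L^q(m_n)}\le C2^{k-n}m_k(e)^{1/q},\qquad\|\psi^e_n\|_{L^q(m_n)}\le Cm_k(e)^{1/q}.$$

*Proof.* Call these two norms $\Omega_n$ and $N_n$. The bound on $\Omega_n$ follows from Proposition 4.2(c). Since $\nu$ has marginals $m_n$ and $m_{n+1}$,
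$$N_{n+1}^q-N_n^q=\sum_{f,f'}\nu(f,f')\big(|\psi^e_{n+1}(f')|^q-|\psi^e_n(f)|^q\big).$$
When $\nu(f,f')\ne0$, we have $|\psi^e_{n+1}(f')-\psi^e_n(f)|\le27\,\omega\psi^e_n(f)$. By Hölder's inequality the sum is at most $C\Omega_n(N_n+\Omega_n)^{q-1}$. Hence $N_{n+1}\le N_n+C\Omega_n$. ∎

Let $e$ be an edge of level $k$ at $x_k$. Summing the $L^1$ bounds over the edges of level $k$ near $x$ gives $m_n(B(x,r_k))\le Cm_k(e)$. By Hölder's inequality,
$$m_k(e)=\int\psi_n^e\,dm_n\le Cm_k(e)^{1/p'}\,m_n(B(x,Cr_k))^{1/p}.$$
Letting $n\to\infty$, we conclude that
$$\mu(B(x,r_k))\text{ is comparable to }m_k(e).\tag{5.4}$$
So $\mu$ is doubling for $d$, and therefore for $\theta$.

### 5.3 Completion of the proof of Theorem 2.3

Let $u$ be $\theta$-Lipschitz. On the edges of level $n$ put $\sigma_n=du/dh_n$. These functions are uniformly bounded. Along a further subsequence, $\sigma_nm_n$ converges weakly to $\sigma\mu$ for some $\sigma\in L^\infty(\mu)$. For $s\in\mathbb R$ put $u_s=u-sh$ and
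$$A_n(x)=\Big(\frac1{\mu(B(x,Cr_n))}\int_{B(x,Cr_n)}|\sigma-s|^p\,d\mu\Big)^{1/p}.$$

**Lemma 5.3.** *For every edge $e=(v,v')$ of level $k$,*
$$|u_s(\bar v')-u_s(\bar v)|\le C\rho_k(v)A_k(v).$$

*Proof.* Write $\psi_n=\psi_n^e$. Summation by parts against the flow $\psi_nJ_n$ gives
$$J_k(e)\big(u_s(\bar v')-u_s(\bar v)\big)=\lim_{n\to\infty}\int\psi_n(\sigma_n-s)\,dm_n .\tag{5.5}$$
For $l\ge k$, use a partition of unity to construct a continuous function $\Psi_l$ on $X$. Its value at each point is a convex combination of the values of $\psi_l$ on the edges within $2C_0r_l$. It is supported in $B(v,Cr_k)$. By (5.4) and Lemma 5.2,
$$\|\Psi_l\|_{L^{p'}(\mu)}\le Cm_k(e)^{1/p'}.$$
For $n\ge l$ we have $\psi_n=\sum_f\psi_l(f)\psi^f_n$ and $\sum_f\psi_n^f=1$, where $f$ runs over the edges of level $l$. On the support of $\psi_n^f$ we have $|\Psi_l-\psi_l(f)|\le\omega\psi_l(f)$. So Lemma 5.2 gives
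$$\int|\psi_n-\Psi_l|\,dm_n\le C\sum_fm_l(f)\,\omega\psi_l(f)\le C2^{k-l}m_k(e).$$
Therefore (5.5) equals $\lim_l\int\Psi_l(\sigma-s)\,d\mu$. By Hölder's inequality and (5.4), its absolute value is at most $Cm_k(e)A_k(v)$. Divide by $J_k(e)$. ∎

For each $x$, the points $\overline{x_n}$ converge to $x$, and $\overline{x_n}=\overline{Sx_n}$. The vertices $Sx_n$ and $x_{n+1}$ are joined by boundedly many edges of level $n+1$. If $k$ is as in the definition of $\Theta(x,y)$, then $x_k$ and $y_k$ are joined by boundedly many edges of level $k$. Summing Lemma 5.3 along these edges, and enlarging the constant in $A_n$, we obtain
$$|u_s(x)-u_s(y)|\le C\sum_{n\ge k}\big(\rho_n(x)A_n(x)+\rho_n(y)A_n(y)\big).\tag{5.6}$$

Let $x$ be a Lebesgue point of $\sigma$, and take $s=\sigma(x)$. Fix $N$. As $y\to x$, the doubling property shows that the terms of (5.6) with $n\le k+N$ are $o(\rho_k(x))$. By (5.1), the remaining terms sum to at most $C2^{-N}\|\sigma\|_\infty\rho_k(x)$. Hence $u_s(y)-u_s(x)=o(\theta(x,y))$. The lower bound on the oscillation of $h$ shows that $\sigma(x)$ is the only number with this property, and that
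$$|\sigma|\le C\operatorname{Lip}u\qquad\mu\text{-a.e.}$$
This proves (b), with $\partial u=\sigma$.

Now take $s=0$, and let $B$ be a $\theta$-ball of radius $r$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator of $\mu$, and put
$$\Phi=\big(\mathcal M((\operatorname{Lip}u)^p\mathbf 1_{CB})\big)^{1/p}.$$
By (5.1) and (5.6), $|u(x)-u(y)|\le Cr(\Phi(x)+\Phi(y))$ for $x,y\in B$. Since $p>1$, the weak type $(1,1)$ estimate for $\mathcal M$ implies
$$\frac1{\mu(B)}\int_B\Phi\,d\mu\le C\Big(\frac1{\mu(CB)}\int_{CB}(\operatorname{Lip}u)^p\,d\mu\Big)^{1/p}.$$
Averaging over $x,y\in B$ proves (a).

Finally, replace $\theta$ by its length metric. As recalled in Subsection 2.1, this is a bi-Lipschitz change. It preserves (a) and (b), and the new metric is geodesic because $X$ is compact. ∎

## 6 Further remarks and open problems

Theorem 2.3 constructs its own Dirichlet form, so it does not decide the attainment problem of [KM] for a given diffusion. It shows that on an annularly linearly connected space, non-attainment is never forced by the conformal gauge alone.

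The measure $\mu$ cannot in general be made Ahlfors regular. An Ahlfors $Q$-regular space with a $(1,p)$-Poincaré inequality, $1<p\le Q$, attains its conformal dimension (see [MT]), and the examples in [AE1, AE2] do not.

In our construction the parameter $a$ grows as $p\downarrow1$, and the densities in Lemma 5.2 need not be bounded.

**Problem 6.1.** Does Theorem 2.3 hold for $p=1$?

Condition (A2) is not necessary. The interval and the two-dimensional Sierpiński gasket carry Gaussian diffusions in their gauges, whereas the Vicsek set does not.

**Problem 6.2.** Characterize the compact doubling spaces satisfying (A1) that are quasisymmetric to PI spaces.

## References

[AE1] R. Anttila, S. Eriksson-Bique, On constructions of fractal spaces using replacement and the combinatorial Loewner property, arXiv:2406.08062.

[AE2] R. Anttila, S. Eriksson-Bique, Cartesian products of Sierpiński carpets do not attain their conformal dimension, arXiv:2604.19600.

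[BK] M. Bonk, B. Kleiner, Quasisymmetric parametrizations of two-dimensional metric spheres, *Invent. Math.* 150 (2002).

[BoK] M. Bourdon, B. Kleiner, Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups, *Groups Geom. Dyn.* 7 (2013).

[BP] M. Bourdon, H. Pajot, Poincaré inequalities and quasiconformal structure on the boundary of some hyperbolic buildings, *Proc. Amer. Math. Soc.* 127 (1999).

[Car] M. Carrasco Piaggio, On the conformal gauge of a compact metric space, *Ann. Sci. Éc. Norm. Supér.* 46 (2013).

[Che] J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, *Geom. Funct. Anal.* 9 (1999).

[CE] J. Cheeger, S. Eriksson-Bique, Thin Loewner carpets and their quasisymmetric embeddings in $S^2$, *Comm. Pure Appl. Math.* 76 (2023).

[CK] J. Cheeger, B. Kleiner, Inverse limit spaces satisfying a Poincaré inequality, *Anal. Geom. Metr. Spaces* 3 (2015).

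[GP] A. Georgakopoulos, P. Papasoglu, Graph minors and metric spaces, arXiv:2305.07456.

[HK] J. Heinonen, P. Koskela, Quasiconformal maps in metric spaces with controlled geometry, *Acta Math.* 181 (1998).

[HKST] J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, *Sobolev Spaces on Metric Measure Spaces*, Cambridge University Press, 2015.

[KM] N. Kajino, M. Murugan, On the conformal walk dimension: Quasisymmetric uniformization for symmetric diffusions, *Invent. Math.* 231 (2023); arXiv:2008.12836.

[Kig] J. Kigami, Measurable Riemannian geometry on the Sierpinski gasket: the Kusuoka measure and the Gaussian heat kernel estimate, *Math. Ann.* 340 (2008).

[Kle] B. Kleiner, The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity, *Proc. ICM 2006*, Vol. II.

[KS] B. Kleiner, A. Schioppa, PI spaces with analytic dimension 1 and arbitrary topological dimension, *Indiana Univ. Math. J.* 66 (2017).

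[Laa] T. Laakso, Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincaré inequality, *Geom. Funct. Anal.* 10 (2000).

[LLPSU] A. Lazarus, D. Loeb, J. Propp, W. Stromquist, D. Ullman, Combinatorial games under auction play, *Games Econom. Behav.* 27 (1999).

[LEC] A. Lempel, S. Even, I. Cederbaum, An algorithm for planarity testing of graphs, in *Theory of Graphs (Rome, 1966)*, Gordon and Breach, 1967.

[Mac1] J. Mackay, Existence of quasi-arcs, *Proc. Amer. Math. Soc.* 136 (2008).

[Mac2] J. Mackay, Spaces and groups with conformal dimension greater than one, *Duke Math. J.* 153 (2010).

[MT] J. Mackay, J. Tyson, *Conformal Dimension: Theory and Application*, American Mathematical Society, 2010.

[MTW] J. Mackay, J. Tyson, K. Wildrick, Modulus and Poincaré inequalities on non-self-similar Sierpiński carpets, *Geom. Funct. Anal.* 23 (2013).

[Sem] S. Semmes, Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincaré inequalities, *Selecta Math.* 2 (1996).

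[VK] A. Vol'berg, S. Konyagin, On measures with the doubling condition, *Math. USSR-Izv.* 30 (1988).
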